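\documentclass[reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\ds}{\,\mathrm{d}s}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title[Extremal partitions of unity]{Extremal partitions of unity and \\ the weighted Hilbert inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve an extremal problem for partitions of unity on the real line and show that its value is the maximum of Hilbert's form over all choices of phases. As an application, we prove that the optimal constant in the weighted Hilbert-Montgomery-Vaughan inequality lies between $3.155$ and $3.184$. The upper bound improves Preissmann's constant $4.132\ldots$ and goes beyond the constant $3.2$ claimed by Selberg.
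\end{abstract}

\maketitle

\section{Introduction}

Let $N\ge2$ and let $\lambda_1,\ldots,\lambda_N$ be distinct real numbers. We call measurable functions $q_1,\ldots,q_N:\R\to[0,1]$ a {\it subpartition of unity} if $\sum_n q_n\le1$ almost everywhere, and we define the {\it cost} of $q_n$ by
\[
p_n:=\frac1{2\pi}\int_{-\infty}^\infty\frac{\log(1/q_n(x))}{(x-\lambda_n)^2}\dx .
\]
The {\it entropy} of finitely many non-negative numbers $w_n$, with sum $W$, is $E(w_1,\ldots,w_N):=\sum_n w_n\log(W/w_n)$, where terms with $w_n=0$ are omitted. Our starting point is an exact relation between these notions and Hilbert's form
\[
Q(a):=i\sum_{m\ne n}\frac{a_m\overline a_n}{\lambda_m-\lambda_n}\qquad(a\in\C^N),
\]
which is real-valued and satisfies $Q(\overline a)=-Q(a)$.

\begin{theorem}\label{Thm1}
Let $\lambda_1,\ldots,\lambda_N$ be distinct real numbers.
\begin{itemize}
\item[(i)] For every subpartition of unity with finite costs and every $a\in\C^N$,
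\[
|Q(a)|\le\sum_{n=1}^Np_n|a_n|^2 .
\]
\item[(ii)] Let $b_1,\ldots,b_N>0$ and $w_n(x):=b_n/(x-\lambda_n)^2$. Then
\begin{equation}\label{entropy}
\max_{|a_n|^2=b_n}|Q(a)|=\min_{q}\sum_{n=1}^Nb_np_n=\frac1{2\pi}\int_{-\infty}^\infty E\big(w_1(x),\ldots,w_N(x)\big)\dx .
\end{equation}
The minimum, taken over all subpartitions of unity, is attained by $q_n=w_n/\sum_mw_m$.
\end{itemize}
\end{theorem}

We apply this to the weighted inequality of Montgomery and Vaughan \cite{MV}.

\begin{theorem}[Weighted Hilbert-Montgomery-Vaughan inequality]\label{Thm2}
Write $\delta_n:=\min_{m\ne n}|\lambda_m-\lambda_n|$, and let $C^*$ be the least constant $C$ such that
\begin{equation}\label{HMV}
\Bigg|\sum_{\substack{m,n=1\\ m\ne n}}^N\frac{a_m\overline a_n}{\lambda_m-\lambda_n}\Bigg|\le C\sum_{n=1}^N\frac{|a_n|^2}{\delta_n}
\end{equation}
for all $N\ge2$, all distinct real $\lambda_1,\ldots,\lambda_N$ and all $a_1,\ldots,a_N\in\C$. Then
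\[
3.155<C^*<3.184 .
\]
\end{theorem}

For equally spaced points the best constant in \eqref{HMV} is $\pi$, by a theorem of Schur \cite{S}. Montgomery and Vaughan \cite{MV} proved that $C^*\le\frac32\pi$ and asked whether $C^*=\pi$. The best upper bound in the literature is Preissmann's \cite{P},
\[
C^*\le\pi\sqrt{1+\tfrac23\sqrt{\tfrac65}}=4.132\ldots
\]
Selberg claimed the bound $3.2$ (see \cite[p.~557]{M}), but no record of his argument is known. Yangjit \cite{Y} showed that the reduction used in \cite{MV} and \cite{P} cannot give a constant below $3.19497$. Carneiro and Littmann \cite{CL} introduced a different approach: they found the optimal monotone majorant of exponential type for the signum function and deduced \eqref{HMV} with $C=2\pi$. In the opposite direction, Rodgers \cite{R} recently answered the question of Montgomery and Vaughan in the negative. His example gives a lower bound of about $\pi+1.68\cdot10^{-8}$, and his numerical experiments suggested that $C^*$ might be near $3.143$.

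\smallskip

Theorem \ref{Thm2} proves Selberg's claim, with a constant below Yangjit's barrier, and rules out the value $3.143$. As in \cite{CL}, we derive \eqref{HMV} from an extremal problem. The majorant in \cite{CL} is optimal, so the problem itself has to be changed, and Theorem \ref{Thm1} supplies one that loses nothing. For this reason it also yields lower bounds. We do not determine $C^*$ exactly; our two bounds differ by less than one percent.

\smallskip

The proof of Theorem \ref{Thm1}\,(i) is a boundary form of the classical positivity of Pick matrices (see \cite{AM}). Lemma \ref{spacing} is modelled on the spacing lemma of Preissmann and Shan, as presented in \cite[Section 2]{Y}. The idea of placing a much finer progression next to a given point comes from \cite{R}; here it is iterated over arbitrarily many scales. For other function-theoretic work on \eqref{HMV}, see \cite{Li} and \cite{MVa}.

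\section{An upper bound in the weighted \\ Hilbert-Montgomery-Vaughan inequality}

Theorem \ref{Thm1} is proved in Section \ref{Sec4}, and we take it for granted until then. Here we construct a subpartition of unity with $p_m\le3.18398/\delta_m$ for all $m$.

\subsection{Proof of the upper bound in Theorem \ref{Thm2}}
Put
\[
h_0(t):=\frac{18}{5t(t+6)},\qquad
h(t):=\begin{cases}-\log\big(1-e^{-10t^2/3}\big),&0<t\le\frac12,\\ h_0(t),&t>\frac12.\end{cases}
\]
Let $H_n(x):=h(|x-\lambda_n|/\delta_n)$ and define
\[
q_m(x):=\big(1-e^{-H_m(x)}\big)\exp\bigg(-\sum_{n:\,|x-\lambda_n|<|x-\lambda_m|}H_n(x)\bigg).
\]
For all but finitely many $x$, the distances $|x-\lambda_n|$ are positive and distinct. When they are arranged in increasing order, $\sum_m q_m(x)$ telescopes to $1-\exp(-\sum_nH_n(x))\le1$. Thus the $q_m$ form a subpartition of unity.

To compute the costs, set
\[
K(s):=\frac1{(1+s)^2}+\frac{\mathbf 1_{\{s<1/2\}}}{(1-s)^2},\qquad
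\Theta(y):=\frac1{2\pi}\int_0^\infty h(t)K(ty)\dt,
\]
and
\[
A:=-\frac1\pi\int_0^\infty\log\big(1-e^{-h(t)}\big)\frac{\mathrm dt}{t^2}.
\]
A point $\lambda_n$ at distance $d$ from $\lambda_m$ contributes to $p_m$ the amount
\[
\frac1{2\pi}\int_{d/2}^\infty h\Big(\frac{|x-d|}{\delta_n}\Big)\frac{\mathrm dx}{x^2}=\frac{\delta_n}{d^2}\,\Theta\Big(\frac{\delta_n}{d}\Big),
\]
as one sees by putting $x=d\pm\delta_nt$. Therefore
\begin{equation}\label{cost}
p_m=\frac A{\delta_m}+\sum_{n\ne m}\frac{\delta_n}{(\lambda_m-\lambda_n)^2}\,\Theta\Big(\frac{\delta_n}{|\lambda_m-\lambda_n|}\Big).
\end{equation}
We estimate this with two lemmas. For $0\le y\le1$, let
\[
X(y):=\min\big\{0.066\max(y-\tfrac14,0),\ 0.0252\,(2-y)\big\},\qquad F(y):=\frac{0.865}{1+y}+X(y).
\]

\begin{lemma}\label{spacing}
Let $0<x_1<\cdots<x_J$ and $\eta_1,\ldots,\eta_J>0$ satisfy $\eta_1\le x_1$ and $x_{j+1}-x_j\ge\max(\eta_j,\eta_{j+1})$ for $j<J$. Then
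\[
\sum_{j=1}^J\frac{\eta_j}{x_j^2}\,F\Big(\frac{\eta_j}{x_j}\Big)\le\frac{0.89494}{x_1}.
\]
\end{lemma}

\begin{lemma}\label{numerical}
We have $A<1.3941$, and $\Theta(y)\le F(y)$ for $0<y\le1$.
\end{lemma}

In \eqref{cost}, replace $\Theta$ by $F$ and apply Lemma \ref{spacing} separately to the points on each side of $\lambda_m$. The $x_j$ are their distances to $\lambda_m$, so that $x_1\ge\delta_m$, and the $\eta_j$ are the corresponding $\delta_n$. We obtain
\[
\delta_mp_m\le1.3941+2\cdot0.89494=3.18398,
\]
and Theorem \ref{Thm1}\,(i) gives $C^*<3.184$.

\subsection{Proof of Lemma \ref{spacing}}
For $r\ge1$ put $e(r):=r^{-2}X(1/r)$, which vanishes for $r\ge4$, and
\[
R(r):=\frac{0.865}r+e(r)+e(r+1)+e(r+2).
\]
Then $R(r)-R(r+1)=r^{-2}F(1/r)$, and
\[
R(1)=0.865+0.0252+\frac{0.0165}4+\frac{0.0055}9<0.89494 .
\]

The function $rR(r)$ is non-increasing on $[1,\infty)$. Indeed, $yX(y)$ is non-decreasing on $[0,1]$, which takes care of $re(r)$. For $\ell=1,2$, the function
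\[
re(r+\ell)=\frac r{(r+\ell)^3}\cdot0.066\max\Big(1-\frac{r+\ell}4,\,0\Big)
\]
is a product of two non-negative, non-increasing functions of $r\ge1$.

The function $rR(r+1)$ is non-decreasing on $(0,\infty)$. Indeed, $0\le X\le0.0504$ and $X$ is Lipschitz with constant $0.066$, so $|e'(s)|\le0.17s^{-3}$ almost everywhere. The derivative of $rR(r+1)$ is therefore at least $0.865(r+1)^{-2}-0.51\,r(r+1)^{-3}>0$.

Let $\Psi(x,\eta):=\eta^{-1}R(x/\eta)$ for $0<\eta\le x$. We have just shown that, for fixed $x$, the function $\Psi(x,\eta)$ is non-decreasing in $\eta$ and $\Psi(x+\eta,\eta)$ is non-increasing in $\eta$. With $g=x_{j+1}-x_j$, it follows that
\[
\Psi(x_{j+1},\eta_{j+1})\le\Psi(x_j+g,g)\le\Psi(x_j+\eta_j,\eta_j).
\]
The $j$-th term of our sum equals $\Psi(x_j,\eta_j)-\Psi(x_j+\eta_j,\eta_j)$. Hence the sum is at most $\Psi(x_1,\eta_1)\le\Psi(x_1,x_1)=R(1)/x_1$. \qed

\subsection{Proof of Lemma \ref{numerical}}
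All the decimals below are values of explicit elementary expressions. The product formula for $\sinh$, together with $\log(1+u)\ge u-u^2/2$, gives
\begin{equation}\label{taylor}
-\log(1-e^{-z})=-\log z+\frac z2-\log\frac{\sinh(z/2)}{z/2}\le-\log z+\frac z2-\frac{z^2}{24}+\frac{z^4}{2880}\qquad(z>0).
\end{equation}

\smallskip
\noindent{\it Step 1: the constant $A$.} The range $t\le\frac12$ contributes exactly $\frac53$ to $\pi A$. On the remaining range we use \eqref{taylor} with $z=h_0(t)$. We have
\[
-\int_{1/2}^\infty\frac{\log h_0}{t^2}\dt=2+2\log\frac{65}{72}+\frac{\log13}6,\qquad
\frac12\int_{1/2}^\infty\frac{h_0}{t^2}\dt=\frac12+\frac{\log13}{120}.
\]
Jensen's inequality for the probability measure $\frac38t^{-4}\dt$, whose mean is $\frac34$, gives $\int_{1/2}^\infty h_0^2\,t^{-2}\dt\ge\frac{512}{675}$. Also $\int_{1/2}^\infty h_0^4\,t^{-2}\dt\le\frac{32}5\big(\frac{36}{65}\big)^4<0.61$. Adding up, we find $\pi A<4.3796$, so $A<1.3941$.

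\smallskip
\noindent{\it Step 2: an elementary majorant for $\Theta$.} Since $K(0)=2$,
\begin{equation}\label{split}
\Theta(y)=\frac1\pi\int_0^\infty h\dt-\frac3{10\pi}\,G(6y)-\frac1{2\pi}\int_0^{1/2}(h_0-h)(t)\,\big(K(ty)-2\big)\dt,
\end{equation}
where
\begin{align}
G(x)&:=\int_0^\infty\Big(\frac1s-\frac1{s+x}\Big)\big(2-K(s)\big)\ds \label{Gint}\\
&\phantom{:}=2\log x+\frac{x-1-\log x}{(x-1)^2}+\frac1{1+x}+\frac{\log(2+1/x)}{(1+x)^2}.\nonumber
\end{align}
The second line follows by partial fractions, and its second term is read as $\frac12$ at $x=1$.

For $0<t\le\frac12$, the identity in \eqref{taylor} and the inequality $\log u\le u-1$ give
\[
h(t)\le2\log\frac1{4t}+\log\frac{24}5+\frac5{12}<\frac1{2t}<h_0(t).
\]
Moreover, \eqref{taylor} gives
\[
\int_0^{1/2}t^\ell h(t)\dt\le\frac1{2^{\ell+1}}\bigg(\frac{\log(6/5)}{\ell+1}+\frac2{(\ell+1)^2}+\frac{5/6}{2(\ell+3)}-\frac{(5/6)^2}{24(\ell+5)}+\frac{(5/6)^4}{2880(\ell+9)}\bigg).
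\]
This bound, and direct integration of $t^\ell h_0$, yield the following values.
\[
\begin{array}{r|ccccc}
\ell&0&2&4&6&8\\ \hline
\int_0^{1/2}t^\ell h\ \le&1.157722&0.045277&0.005400&0.000864&0.0001575\\[2pt]
\int_0^{1/2}t^\ell h_0\ \ge&&0.071077&0.008790&0.001458&0.0002727
\end{array}
\]
In particular, $\frac1\pi\int_0^\infty h\dt\le\frac1\pi\big(1.157722+\frac35\log13\big)<0.8584$. For $s<\frac12$ we have $K(s)-2=\sum_{n\ge1}(4n+2)s^{2n}$. We keep the first four terms of this series in \eqref{split} and obtain, for $0<y\le1$,
\[
\Theta(y)\le0.8584-\frac3{10\pi}G(6y)-P(y),
\]
where $P(y):=0.02463y^2+0.00539y^4+0.00132y^6+0.00033y^8$. It now suffices to prove that
\begin{equation}\label{goal}
\Delta(y):=0.8584-\frac3{10\pi}G(6y)-P(y)-\frac{0.865}{1+y}\le X(y)\qquad(0<y\le1).
\end{equation}

\smallskip
\noindent{\it Step 3: the shape of $G$.} By \eqref{Gint},
\[
\big(x+\tfrac12\big)^3G''(x)=2\int_0^\infty\big(K(s)-2\big)\Big(\frac{x+1/2}{x+s}\Big)^3\ds .
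\]
Since $K-2$ is positive on $(0,\frac12)$ and negative on $(\frac12,\infty)$, the integrand decreases with $x$. Hence there is $x_*\in[0,\infty]$ such that $G$ is convex on $(0,x_*)$ and concave on $(x_*,\infty)$. We compute
\[
G(\tfrac16)=0.1815\ldots,\quad G(\tfrac13)=0.4299\ldots,\quad G(\tfrac12)=0.6690\ldots,\quad G'(\tfrac16)=1.452\ldots
\]
As $G(\frac16)+G(\frac12)<2G(\frac13)$, we have $x_*<\frac12$.

Let $T$ be the tangent line to $G$ at $\frac16$. Then $T(\frac12)<0.666<G(\frac12)$, which forces $x_*>\frac16$. So $G\ge T$ on $(0,x_*]$ by convexity, and then on $[x_*,\frac12]$ by concavity. In particular,
\begin{equation}\label{tangent}
G(x)\ge1.45x-0.061\qquad(0<x\le\tfrac12).
\end{equation}

\smallskip
\noindent{\it Step 4: proof of \eqref{goal}.} Suppose first that $y\le\frac1{12}$, and put $x=6y$. By \eqref{tangent},
\[
\Delta(y)\le\frac{0.865x}{6+x}-0.138x-0.0007\le\big(\sqrt{0.865}-\sqrt{0.828}\,\big)^2-0.0007<0 .
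\]

On $[\frac1{12},1]$ the function $G(6y)$ is concave, so
\[
-\Delta''(y)\le\frac{1.73}{(1+y)^3}+P''(1)\le\frac{1.73}{(1+y)^3}+0.173 .
\]
This is at most $1.54$ throughout, and at most $0.5$ for $y\ge\frac34$. On each interval $[\frac j{12},\frac{j+1}{12}]$, the function $\Delta$ therefore exceeds its chord by at most $1.54/1152<0.0014$, and by at most $0.5/1152<0.0005$ if $j\ge9$. The function $X$ is concave on each of these intervals. So we only need $X-\Delta\ge0.0014$ at the points $j/12$ with $1\le j\le9$, and $X-\Delta\ge0.0005$ at those with $9\le j\le12$. Table \ref{table1} verifies this. \qed

\begin{table}[ht]
\[
\begin{array}{r|c|r|r||r|c|r|r}
j&G(j/2)&10^4\Delta\le&10^4X&j&G(j/2)&10^4\Delta\le&10^4X\\ \hline
1&0.6691&-41&0&7&2.9681&196&220\\
2&1.2747&-54&0&8&3.1843&232&275\\
3&1.7460&-18&0&9&3.3793&256&315\\
4&2.1283&37&55&10&3.5569&268&294\\
5&2.4492&95&110&11&3.7198&265&273\\
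6&2.7255&150&165&12&3.8705&247&252
\end{array}
\]
\caption{Values at $y=j/12$. The values of $G$ are rounded to four places.}\label{table1}
\end{table}

\section{A lower bound in the weighted \\ Hilbert-Montgomery-Vaughan inequality}

Suppose, for a contradiction, that \eqref{HMV} always holds with $C=\kappa:=3.155$. We attach a finite number $\sigma$ to this assumption and show that $\sigma>0.979$ and $\sigma<0.964$.

The entropy $E$ is non-negative, homogeneous of degree one and non-decreasing in each variable. For two lists $w,w'$ it satisfies the chain rule
\begin{equation}\label{chain}
E(w,w')=E(w)+E\Big(\sum_nw_n,\,w'\Big).
\end{equation}

\subsection{The number $\sigma$}
A {\it system} in a compact interval $I$ is a finite, possibly empty, family of triples $(\lambda_n,d_n,b_n)$ such that
\[
d_n,b_n>0,\qquad[\lambda_n-d_n,\lambda_n+d_n]\subset I,\qquad|\lambda_m-\lambda_n|\ge d_n\ \text{ for }m\ne n.
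\]
Write $w(x)$ for the list of the numbers $w_n(x)=b_n/(x-\lambda_n)^2$. The {\it gain} of the system at level $\beta>0$ is
\[
\frac1{2\pi}\int_IE\big(\beta,w(x)\big)\dx-\kappa\sum_n\frac{b_n}{d_n}.
\]
Let $\sigma\ge0$ be the supremum of the gains at level $1$ of the systems in $[0,1]$. An affine change of variable, with the $b_n$ multiplied by $\beta|I|^2$, shows that the supremum of the gains at level $\beta$ in $I$ equals $\sigma\beta|I|$.

The number $\sigma$ is finite. To see this, take a non-empty system in $[1,2]$ and adjoin the point $\lambda_0=0$ with $b_0=1$. Then $\delta_0\ge1$, $\delta_n\ge d_n$, and $w_0\ge\frac14$ on $[1,2]$. By \eqref{entropy} and our assumption,
\[
\frac1{2\pi}\int_1^2E\big(\tfrac14,w\big)\dx\le\frac1{2\pi}\int_{-\infty}^\infty E(w_0,w)\dx\le\kappa+\kappa\sum_n\frac{b_n}{d_n}.
\]
Hence $\sigma\le4\kappa$.

\subsection{Long progressions: $\sigma>0.979$}
Call a zero-free analytic function $g$ on the upper half-plane {\it outer} if $\log|g|$ is the Poisson integral of its boundary values. Examples are rational functions with no zeros or poles in that half-plane, functions with values in an open half-plane whose boundary passes through $0$, and their products and quotients (see \cite[Chapter II]{G}). If $g$ is outer and $|g|\le1$ on $\R$, then monotone convergence gives
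\begin{equation}\label{normal}
\frac1{2\pi}\int_{-\infty}^\infty\frac{\log(1/|g(x)|^2)}{(x-\lambda)^2}\dx=\lim_{y\to0^+}\frac1y\log\frac1{|g(\lambda+iy)|}.
\end{equation}

Let $c:=\kappa^2-\pi^2$ and $W(x):=c+\sum_{n\in\Z}(x-n)^{-2}=c+\pi^2/\sin^2\pi x$. Consider the system $(n,1,1)_{1\le n\le k}$ in $[0,k+1]$ at level $c$. For fixed $M$ we keep, on each interval $[j,j+1]$ with $M\le j\le k-M$, only the points with $|n-j|<M$. Dividing by $k+1$ and letting $k\to\infty$, we get
\[
\sigma c\ge\frac1{2\pi}\int_0^1E\Big(c,\big((x-n)^{-2}\big)_{|n|<M}\Big)\dx-\kappa .
\]
Now let $M\to\infty$. By monotone convergence and the periodicity of $W$,
\begin{equation}\label{lattice}
\sigma c\ge\frac c{2\pi}\int_0^1\log\frac{W(x)}c\dx+\frac1{2\pi}\int_{-\infty}^\infty\frac{\log(x^2W(x))}{x^2}\dx-\kappa .
\end{equation}

The function $\varphi(z):=\pi\cot\pi z-i\kappa$ has negative imaginary part in the upper half-plane, so it is outer, and $|\varphi|^2=W$ on $\R$. Since $|\varphi(iy)|\to\kappa+\pi$ as $y\to\infty$, we have $\int_0^1\log W\dx=2\log(\kappa+\pi)$. Since $z\varphi(z)=1-i\kappa z+O(z^2)$, formula \eqref{normal} with $g(z)=1/(z\varphi(z))$ shows that the last two terms of \eqref{lattice} cancel. Therefore
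\begin{equation}\label{sigmalow}
\sigma\ge\frac1{2\pi}\log\frac{\kappa+\pi}{\kappa-\pi}>0.979 .
\end{equation}

\subsection{Passing to the next scale}
We now surround a progression by small, nearly optimal systems and compare the result with the definition of $\sigma$.

\begin{lemma}\label{closure}
For all non-zero $z_1,\ldots,z_k\in\C$,
\[
2\operatorname{Re}\sum_{n=1}^kz_n+i\sum_{m\ne n}\frac{z_m\overline z_n}{m-n}-\kappa\sum_{n=1}^k|z_n|^2+\sigma\sum_{n=1}^k\Big(\frac1n+\frac1{k+1-n}\Big)|z_n|^2\le\sigma(k+1).
\]
\end{lemma}

\begin{proof}
Put $b_n=|z_n|^2$ and $w_n(x)=b_n/(x-n)^2$. Fix $L,\varepsilon>0$, let $I=[-L,k+1+L]$, and divide $I\setminus(0,k+1)$ into finitely many intervals $I_j$. Let $\beta_j$ be the minimum of $1+\sum_nw_n$ on $I_j$. In each $I_j$ choose a system, with list $w^{(j)}$, whose gain at level $\beta_j$ is at least $(\sigma-\varepsilon)\beta_j|I_j|$.

These systems, together with the triples $(n,1,b_n)$, form a system in $I$. At level $1$ its entropy is at least $E(1,w)$ everywhere. On $I_j$, by monotonicity and \eqref{chain}, it is at least
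\[
E\big(1,w,w^{(j)}\big)\ge E(1,w)+E\big(\beta_j,w^{(j)}\big).
\]
Consequently
\[
\sigma(k+1+2L)\ge\frac1{2\pi}\int_IE(1,w)\dx-\kappa\sum_nb_n+(\sigma-\varepsilon)\sum_j\beta_j|I_j| .
\]
Let $\varepsilon$ and the mesh tend to $0$, so that the last sum tends to $2L+\int_{I\setminus(0,k+1)}\sum_nw_n\dx$. Cancel $2\sigma L$ and let $L\to\infty$. This gives
\[
\sigma(k+1)\ge\frac1{2\pi}\int_{-\infty}^\infty E(1,w)\dx-\kappa\sum_nb_n+\sigma\sum_n\Big(\frac1n+\frac1{k+1-n}\Big)b_n .
\]

By homogeneity, the substitution $x=-1/t$ turns the integral into the one in \eqref{entropy} for the points $t_0=0$, $t_n=-1/n$ with weights $1$, $b_n/n^2$. For these points take $a_0=-i$ and $a_n=z_n/n$. Since $t_m-t_n=(m-n)/(mn)$ for $m,n\ge1$, Theorem \ref{Thm1}\,(ii) gives
\[
\frac1{2\pi}\int_{-\infty}^\infty E(1,w)\dx\ge Q(a)=2\operatorname{Re}\sum_nz_n+i\sum_{m\ne n}\frac{z_m\overline z_n}{m-n}. \qedhere
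\]
\end{proof}

\subsection{Proof of the lower bound in Theorem \ref{Thm2}}
Apply Lemma \ref{closure} with $k=20$ and $z_n=(u_n+iv_n)/43$, where $u_{21-n}=u_n$, $v_{21-n}=-v_n$, and the first ten values are listed below. The last row gives $U_n:=\sum_{m\ne n}u_m/(m-n)$, truncated to two places. Note that $U_{21-n}=-U_n$.
{\small
\[
\begin{array}{c|rrrrrrrrrr}
n&1&2&3&4&5&6&7&8&9&10\\ \hline
u_n&-65&-28&6&33&55&71&84&92&97&100\\
v_n&49&86&94&91&82&70&55&40&24&8\\
U_n&103.45&224.95&261.96&260.34&237.83&203.73&162.49&116.97&71.01&24.00
\end{array}
\]}%
With all sums running from $1$ to $20$, we have
\begin{gather*}
\sum_nu_n=890,\qquad 43^2\cdot i\sum_{m\ne n}\frac{z_m\overline z_n}{m-n}=2\sum_nv_nU_n>488000,\\
\sum_n(u_n^2+v_n^2)=185864,\qquad\sum_n\Big(\frac1n+\frac1{21-n}\Big)(u_n^2+v_n^2)>61511 .
\end{gather*}
After multiplication by $43^2$, the lemma gives
\[
76540+488000-3.155\cdot185864+61511\,\sigma\le38829\,\sigma .
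\]
Thus $22682\,\sigma<21861$, so $\sigma<0.964$. This contradicts \eqref{sigmalow}, and hence $C^*>3.155$. \qed

\section{Extremal partitions of unity: Proof of Theorem \ref{Thm1}}\label{Sec4}

We begin with (i). Since $p_n<\infty$, the function $\log q_n$ is integrable against $(1+x^2)^{-1}\dx$. So there is a bounded outer function $g_n$ with $|g_n|^2=q_n$ almost everywhere on $\R$. By Jensen's inequality, $|g_n|^2$ is at most the Poisson integral of $q_n$, and hence $\sum_n|g_n|^2\le1$ in the upper half-plane. For $y>0$ put $z_n=\lambda_n+iy$. Then
\begin{equation}\label{julia}
|g_n(z_n)|^2=\exp\bigg(-\frac y\pi\int_{-\infty}^\infty\frac{\log(1/q_n(x))}{(x-\lambda_n)^2+y^2}\dx\bigg)\ge e^{-2yp_n}\ge1-2yp_n .
\end{equation}
It follows that $g_\ell(z_n)\to0$ as $y\to0$ whenever $\ell\ne n$.

Let $\Pi$ be the orthogonal projection of $L^2(\R)$ onto the Hardy space $H^2$ of the upper half-plane, and let $f(x):=\sum_ma_m/(x-\overline z_m)$. Each $1/(x-\overline z_m)$ is a multiple of the reproducing kernel at $z_m$, so
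\[
\Pi(\overline{g_\ell}f)(x)=\sum_m\frac{a_m\overline{g_\ell(z_m)}}{x-\overline z_m}.
\]
On the other hand, $\sum_\ell\|\Pi(\overline{g_\ell}f)\|_2^2\le\sum_\ell\int q_\ell|f|^2\dx\le\|f\|_2^2$. We expand both ends of this inequality using
\[
\int_{-\infty}^\infty\frac{\mathrm dx}{(x-\overline z_m)(x-z_n)}=\frac{2\pi i}{z_n-\overline z_m},
\]
and obtain
\[
0\le\sum_{m,n}a_m\overline a_n\,\frac i{z_n-\overline z_m}\Big(1-\sum_\ell\overline{g_\ell(z_m)}\,g_\ell(z_n)\Big).
\]
By \eqref{julia}, the term with $m=n$ is at most $p_n|a_n|^2$. As $y\to0$, the terms with $m\ne n$ have a sum tending to $-Q(a)$. Thus $Q(a)\le\sum_np_n|a_n|^2$. Replacing $a$ by $\overline a$ completes the proof of (i).

\medskip

For (ii), let $W:=\sum_nw_n$ and $q_n:=w_n/W$. The costs $p_n$ are finite, because $\log q_n$ is $O((x-\lambda_n)^2)$ near $\lambda_n$, has logarithmic singularities at the other points, and is bounded at infinity. By the definition of $E$, the sum $\sum_nb_np_n$ equals the right-hand side of \eqref{entropy}. In view of (i), it remains to find $a$ with $|a_n|^2=b_n$ and $|Q(a)|=\sum_nb_np_n$.

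The polynomial $W(x)\prod_n(x-\lambda_n)^2$ has degree $2N-2$ and is positive on $\R$. It therefore equals $|S(x)|^2$, where $S$ is a polynomial of degree $N-1$ with all its zeros in the open lower half-plane. Define $a$ by the partial fraction expansion
\[
f(z):=\frac{S(z)}{\prod_n(z-\lambda_n)}=\sum_n\frac{a_n}{z-\lambda_n}.
\]
Then $|f|^2=W$ on $\R$, and so $|a_n|^2=b_n$. The rational function $g_m(z):=a_m/((z-\lambda_m)f(z))$ is outer, satisfies $|g_m|^2=q_m$ on $\R$, and has the expansion
\[
g_m(z)=1-c_m(z-\lambda_m)+O\big((z-\lambda_m)^2\big),\qquad c_m:=\frac1{a_m}\sum_{n\ne m}\frac{a_n}{\lambda_m-\lambda_n}.
\]
Formula \eqref{normal} gives $p_m=\operatorname{Re}(ic_m)$. Hence
\[
\sum_mb_mp_m=\operatorname{Re}\bigg(i\sum_{m\ne n}\frac{\overline a_ma_n}{\lambda_m-\lambda_n}\bigg)=Q(\overline a)=|Q(a)|,
\]
as required. \qed

\end{document}
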